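\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\title{Non-equilibrium fluctuations of the zero range process in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the non-equilibrium central limit theorem for the symmetric, attractive zero range process in every dimension and for every bounded initial profile. The limit is the linearization of the nonlinear diffusion equation with conservative square root noise that is predicted by fluctuating hydrodynamics. The field is centered at its mean. For smooth, positive profiles the mean can be replaced by the hydrodynamic solution if $d\leq 3$, and in general it cannot if $d\geq 4$. The proof rests on a variance inequality for additive functionals that holds far from equilibrium.
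\end{abstract}

\maketitle

\section{Introduction}

In this paper, we study the symmetric zero range process $(\eta_t)_{t\geq0}$ on the discrete torus $\T^d_N=(N^{-1}\Z/\Z)^d$, with generator
\begin{equation}\label{gen}
L_NF(\eta)=N^2\sum_{x\in\T^d_N}\sum_{y\sim x}g(\eta(x))\big(F(\eta-\delta_x+\delta_y)-F(\eta)\big).
\end{equation}
Here $\eta(x)\in\N_0$ is the number of particles at $x$, and the jump rate $g$ is nondecreasing and Lipschitz with $g(0)=0<g(1)$. The initial law is a product measure with a bounded density profile $\rho_0$. As $N\to\infty$, the empirical measure $\pi^N_t=N^{-d}\sum_x\eta_t(x)\delta_x$ converges to the solution of
\begin{equation}\label{hydro}
\partial_t\rho=\Delta\Phi(\rho)\;\;\textrm{on}\;\;\T^d\times(0,\infty),\qquad\rho(0)=\rho_0,
\end{equation}
where $\Phi(\rho)$ is the mean jump rate at density $\rho$.

Fluctuating hydrodynamics asserts that the corrections to \eqref{hydro} are described by
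\begin{equation}\label{spde}
\partial_t u=\Delta\Phi(u)+N^{-\frac d2}\,\nabla\cdot\big(\sqrt{2\Phi(u)}\,\mathcal N\big),
\end{equation}
where $\mathcal N$ is a vector-valued space-time white noise. This prediction is the first motivation given by Fehrman and Gess \cite{FG19} for their theory of nonlinear diffusion equations with nonlinear, conservative noise. Its most basic consequence comes from writing $u=\rho+N^{-d/2}Y$ and linearizing. The fluctuation field
\[
Y^N_t=N^{\frac d2}\big(\pi^N_t-\E[\pi^N_t]\big)
\]
should converge to the solution of
\begin{equation}\label{OU}
\partial_tY=\Delta\big(\Phi'(\rho)Y\big)+\nabla\cdot\big(\sqrt{2\Phi(\rho)}\,\mathcal N\big).
\end{equation}
For constant $\rho_0$ this is classical. Out of equilibrium it is a long-standing problem of the theory of hydrodynamic limits, see Kipnis and Landim \cite[Chapter~11]{KL}. Our first result solves it for the process \eqref{gen}.

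\begin{thm}\label{thm_clt}
Let $d\geq1$, and assume \eqref{as_g} and \eqref{as_init}. For every $T>0$ and $\beta>\frac d2+2$, the fields $Y^N$ converge in law in $D([0,T];H^{-\beta}(\T^d))$ to the solution of \eqref{OU} in the sense of Definition~\ref{def_OU}.
\end{thm}

The profile $\rho_0$ may be discontinuous, and it may vanish on a set of positive measure. The obstacle to Theorem~\ref{thm_clt} is that the equation for $Y^N$ is not closed. One has to replace the fluctuations of $g(\eta_t(x))$ by $\Phi'(\rho(t,x))$ times those of $\eta_t(x)$, although the law of $\eta_t$ is unknown. This replacement is the Boltzmann--Gibbs principle, which we prove in the following form.

\begin{thm}\label{thm_bg}
Assume \eqref{as_g} and \eqref{as_init}. For every $T>0$ there exists $C>0$ such that, for all continuous functions $H,K$ on $[0,T]\times\T^d$,
\[
\limsup_{N\to\infty}N^{-d}\Var\Big(\int_0^T\sum_{x}\big(H(s,x)g(\eta_s(x))+K(s,x)\eta_s(x)\big)\dd s\Big)\leq C\int_0^T\!\!\int_{\T^d}\big|H\Phi'(\rho)+K\big|^2.
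\]
\end{thm}

The last result determines when the field can be centered at the solution of \eqref{hydro}.

\begin{thm}\label{thm_bias}
Assume \eqref{as_g}, let $\rho_0$ be smooth and positive, and let $\rho^N_0=\rho_0|_{\T^d_N}$ in \eqref{as_init}. For every $T,\varepsilon>0$ there exists $C>0$ such that, for every $\varphi\in C^\infty(\T^d)$,
\begin{equation}\label{bias}
\sup_{t\leq T}\Big|\E[\pi^N_t(\varphi)]-\int_{\T^d}\rho(t)\varphi\Big|\leq C\norm{\varphi}_{C^5}\,N^{-(d\wedge2)+\varepsilon}.
\end{equation}
Consequently, if $d\leq3$, the conclusion of Theorem~\ref{thm_clt} holds for $N^{d/2}(\pi^N_t-\rho(t))$ and every $\beta>\frac d2+5$. If $d\geq4$, this fails already for $g(k)=k$.
\end{thm}

\begin{remark}
The monotonicity of $g$ is essential to the method, and non-attractive rates are not treated. We obtain no rate of convergence in Theorem~\ref{thm_clt}, and we do not give a meaning to the singular equation \eqref{spde} itself.
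\end{remark}

\subsection{Applications}

Equation \eqref{spde} was proposed for the zero range process by Dirr, Stamatakis, and Zimmer \cite{DSZ}. Regularized versions are well-posed by \cite{FG19,FG24}, and Fehrman and Gess \cite{FG23} showed that their large deviations reproduce those of the particle system. Central limit theorems for such equations were proved by Dirr, Fehrman, and Gess \cite{DFG} and by Clini and Fehrman \cite{CF}. Theorem~\ref{thm_clt} supplies the particle side of the comparison at the Gaussian scale: the drift and the noise coefficient of \eqref{spde} give the correct fluctuations about every bounded profile.

A second example is the constant rate $g(k)=\one_{\{k\geq1\}}$, for which $\Phi(\rho)=\rho/(1+\rho)$. Its non-equilibrium fluctuations were found in dimension one by Ferrari, Presutti, and Vares \cite{FPV}. The increments of this rate vanish for $k\geq1$, which makes the equation of Section~\ref{sec_var} degenerate. We include this case.

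Finally, in the setting of Theorem~\ref{thm_bias}, the estimates \eqref{bias} and \eqref{sup_bound} below give
\[
\E\Big|\pi^N_t(\varphi)-\int_{\T^d}\rho(t)\varphi\Big|\leq C_{\varphi,\varepsilon}\big(N^{-\frac d2}+N^{-2+\varepsilon}\big).
\]
This rate in the hydrodynamic limit is optimal up to $\varepsilon$. Algebraic rates were previously obtained by Menegaki and Mouhot \cite{MM}.

\subsection{Relation to previous work and methodology}

The equilibrium Boltzmann--Gibbs principle is due to Brox and Rost \cite{BR}. Out of equilibrium, the results of \cite{FPV}, and of Chang and Yau \cite{CY} for the Ginzburg--Landau model, are one-dimensional. The symmetric exclusion process has a closed, linear equation for its density and can be treated in every dimension, see Ravishankar \cite{Rav} and Gess and Konarovskyi \cite{GK}. Jara and Menezes \cite{JM} treated the weakly asymmetric exclusion process for $d\leq3$ by a refinement of Yau's relative entropy method \cite{Yau}. Their argument requires that the entropy relative to a product measure, which they bound by $CN^{d-2}$ for $d\geq3$, be $o(N^{d/2})$. It therefore stops at $d=3$. We are not aware of an earlier non-equilibrium central limit theorem in $d\geq4$ for a conservative lattice gas with a nonlinear hydrodynamic equation, nor of one for general attractive zero range processes in $d\geq2$.

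In the proof of Theorem~\ref{thm_clt}, the law of $\eta_t$ is compared with a product measure only on boxes of fixed size. Variances are estimated directly, by combining three observations.

First, the response of a functional to the insertion of one particle is carried by a second class particle. Given the trajectory $(\eta_s)$, it solves the discrete equation
\[
\partial_s\psi+a(\eta_s(x))\Delta_N\psi=-h,\qquad a(k)=g(k+1)-g(k).
\]
Representations of this type underlie the work of Naddaf and Spencer \cite{NS} and of Giacomin, Olla, and Spohn \cite{GOS} on gradient fields in equilibrium.

Second, this equation is in non-divergence form with a scalar coefficient. Testing it with $\Delta_N\psi$ gives a gradient estimate that holds for every trajectory. This is the duality estimate of Pierre and Schmitt \cite{PS}, which Bansaye, Moussa, and Mu\~noz-Hern\'andez \cite{BMM} applied to particle approximations of cross-diffusion systems. We extend it to coefficients that vanish for long periods of time.

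Third, the law of $\eta_t$ has a nonincreasing density with respect to an invariant measure. The preservation of monotone densities is familiar from the censoring inequality of Peres and Winkler \cite{PW}. Here it takes the place of the integration by parts formula, which is available only for product measures.

Together these give the variance inequality of Theorem~\ref{thm_var}. It reduces Theorem~\ref{thm_bg} to the ordinary hydrodynamic limit and to a qualitative statement about one second class particle in equilibrium. Relative entropy enters only in Theorem~\ref{thm_bias}, whose proof adapts the method of \cite{JM} to unbounded occupation numbers.

\subsection{Structure of the paper}

Section~\ref{sec_pre} contains the assumptions and some standard facts. The variance inequality is proved in Section~\ref{sec_var}. Theorems~\ref{thm_bg}, \ref{thm_clt}, and \ref{thm_bias} are proved in Sections~\ref{sec_bg}, \ref{sec_clt}, and \ref{sec_bias}. Appendix~\ref{sec_wait} contains the waiting time estimate that is needed for degenerate rates.

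\section{Preliminaries}\label{sec_pre}

\subsection{Assumptions}

The jump rate satisfies, for some $A<\infty$,
\begin{equation}\label{as_g}
g(0)=0<g(1)\quad\textrm{and}\quad0\leq a(k):=g(k+1)-g(k)\leq A\;\;\textrm{for every}\;\;k\in\N_0.
\end{equation}
For $0\leq\phi<\sup g$, consider the law on $\N_0$ with weights proportional to $\phi^k/(g(1)\cdots g(k))$. Its mean is a smooth function of $\phi$ with positive derivative and range $[0,\infty)$. The inverse function is $\Phi$. We write $\nu_\rho$ for the law with mean $\rho$, and also for its product over $\T^d_N$ or $\Z^d$. These products are reversible for \eqref{gen}. We have $\nu_\rho[g]=\Phi(\rho)$ and $\Phi'(0)=g(1)$, and the variance of $\nu_\rho$ is $\chi(\rho)=\Phi(\rho)/\Phi'(\rho)$.

The initial law is, for some $\bar\rho\in(0,\infty)$,
\begin{equation}\label{as_init}
\mu_0=\bigotimes_{x\in\T^d_N}\nu_{\rho^N_0(x)},\quad\textrm{with}\quad0\leq\rho_0^N\leq\bar\rho\quad\textrm{and}\quad\rho_0^N\to\rho_0\;\;\textrm{in}\;\;L^1(\T^d),
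\end{equation}
where $\rho^N_0$ is extended to be piecewise constant. We write $\mu_t$ for the law of $\eta_t$, $P_t$ for the semigroup, $\bar\nu=\nu_{\bar\rho}$, and $\bar\phi=\Phi(\bar\rho)$. The number of particles is conserved, so the process is a mixture of finite Markov chains. Constants $c,C>0$ may depend on $d,g,\bar\rho,T$, but not on $N$.

\subsection{Notation and product measures}

For $u,v:\T^d_N\to\mathbb R$ we set
\[
\langle u,v\rangle_N=N^{-d}\sum_xu(x)v(x),\qquad\Delta_Nu(x)=N^2\sum_{y\sim x}(u(y)-u(x)),\qquad\norm{\nabla_Nu}_N^2=-\langle u,\Delta_Nu\rangle_N.
\]
The associated norm is $\norm{\cdot}_N$, and $\norm{u}_{N,T}^2=\int_0^T\norm{u(s)}_N^2\dd s$. For functions of the configuration, we set
\[
D_xF(\eta)=F(\eta+\delta_x)-F(\eta).
\]
The configuration seen from $x$ is the periodic configuration $S_x\eta(z)=\eta(x+z/N)$ on $\Z^d$. A function on $\N_0^{\Z^d}$ is \emph{local} if it depends on finitely many coordinates.

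If $\nu$ is a product measure with marginal $\nu_\rho$ at $x$, then
\begin{equation}\label{mecke}
\nu\big[g(\eta(x))F(\eta)\big]=\Phi(\rho)\,\nu\big[F(\eta+\delta_x)\big].
\end{equation}
In particular, the Dirichlet form of $N^{-2}L_N$ under $\nu_\rho$ is the sum over edges
\[
\mathcal D(F)=\Phi(\rho)\sum_{\{x,y\}}\nu_\rho\big[(D_yF-D_xF)^2\big].
\]
Since $g(k)>\bar\phi$ for large $k$, there exists $q\in(0,1)$ such that
\begin{equation}\label{tail}
\nu_\rho(j)\leq C\,\Phi(\rho)\,q^{j-k}\,\nu_\rho(k)\quad\textrm{for all}\;\;j>k\;\;\textrm{and}\;\;\rho\leq\bar\rho.
\end{equation}

\begin{lem}\label{lem_poincare}
Every $F\in L^2(\mu_0)$ satisfies $\Var_{\mu_0}(F)\leq C\sum_x\mu_0[(D_xF)^2]$.
\end{lem}

\begin{proof}
By tensorization it suffices to treat one site. The Cauchy--Schwarz inequality gives $(F(j)-F(0))^2\leq C\sum_{k<j}q^{-(j-k)/2}(F(k+1)-F(k))^2$. Multiply by $\nu_\rho(j)$, sum over $j$, and use \eqref{tail}.
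\end{proof}

The next lemma solves the Stein equation of $\nu_\rho$.

\begin{lem}\label{lem_stein}
Let $\rho\in(0,\bar\rho]$ and $\phi=\Phi(\rho)$. Let $V:\N_0\to\mathbb R$ have at most linear growth and satisfy $\nu_\rho[V]=0$. Define
\[
\theta(k)=\frac1{\phi\,\nu_\rho(k)}\sum_{j>k}V(j)\nu_\rho(j).
\]
Then $|\theta(k)|\leq C\sum_{j>k}q^{j-k}|V(j)|$ and $\phi\,\nu_\rho[\theta]=\nu_\rho[kV(k)]$. If $\nu$ is a product measure with marginal $\nu_\rho$ at $x$, then
\begin{equation}\label{stein1}
\nu[V(\eta(x))F]=\phi\,\nu[\theta(\eta(x))D_xF].
\end{equation}
If the marginal at $y\neq x$ is also $\nu_\rho$, then
\begin{equation}\label{stein2}
\nu[V(\eta(x))F]=\phi\,\nu\big[\theta(\eta(x))(D_xF-D_yF)\big]+\nu\big[\theta(\eta(x))(g(\eta(y))-\phi)F\big].
\end{equation}
\end{lem}

\begin{proof}
The first two claims follow from \eqref{tail} and Fubini's theorem. Since $g(k)\nu_\rho(k)=\phi\,\nu_\rho(k-1)$ and $\nu_\rho[V]=0$, we have $V(k)=g(k)\theta(k-1)-\phi\theta(k)$, where the first term is zero for $k=0$. Applying \eqref{mecke} at $x$ gives \eqref{stein1}. Applying it at $y$ then gives \eqref{stein2}.
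\end{proof}

The main example is
\begin{equation}\label{Vrho}
V_\rho(k)=g(k)-\Phi(\rho)-\Phi'(\rho)(k-\rho).
\end{equation}
By \eqref{mecke}, $\nu_\rho[kV_\rho(k)]=\Phi(\rho)-\Phi'(\rho)\chi(\rho)=0$. The corresponding function $\theta_\rho$ therefore satisfies
\begin{equation}\label{thetarho}
\nu_\rho[\theta_\rho]=0\quad\textrm{and}\quad|\theta_\rho(k)|\leq C(1+k).
\end{equation}

\subsection{The limiting equations}

Let $\rho$ be the unique bounded weak solution of \eqref{hydro}. It takes values in $[0,\bar\rho]$. We use the classical hydrodynamic limit together with the one- and two-block estimates, see \cite{GPV} and \cite[Chapter~5]{KL}. These apply because the entropy of $\mu_0$ relative to $\bar\nu$ is $O(N^d)$ and the process is dominated by a stationary one, as recalled in Section~\ref{sec_var}.

\begin{prop}\label{prop_hydro}
Let $G$ be a bounded local function, or let $G(\eta)=g(\eta(0))$. For every $T>0$ and every continuous $H$, in $L^1(\PP)$,
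\[
\lim_{N\to\infty}\int_0^TN^{-d}\sum_xH(s,x)\,G(S_x\eta_s)\dd s=\int_0^T\!\!\int_{\T^d}H(s,x)\,\nu_{\rho(s,x)}[G]\dd x\dd s.
\]
\end{prop}

For $t\geq0$ and $\varphi\in C^\infty(\T^d)$, consider the backward equation
\begin{equation}\label{backward}
\partial_s\psi+\Phi'(\rho)\Delta\psi=0\;\;\textrm{on}\;\;\T^d\times(0,t),\qquad\psi(t)=\varphi.
\end{equation}
We have $c\leq\Phi'(\rho)\leq C$. Testing with $\Delta\psi$ and using the method of continuity shows that there is a unique solution $\psi^{t,\varphi}$ in $\mathcal W_t=H^1(0,t;L^2)\cap L^2(0,t;H^2)\subset C([0,t];H^1)$.

\begin{definition}\label{def_OU}
The \emph{solution of \eqref{OU}} is the centered Gaussian process $Y$ with covariance
\[
\E\big[Y_t(\varphi)Y_{t'}(\varphi')\big]=\int_{\T^d}\chi(\rho_0)\,\psi^{t,\varphi}(0)\,\psi^{t',\varphi'}(0)+2\int_0^{t\wedge t'}\!\!\int_{\T^d}\Phi(\rho)\,\nabla\psi^{t,\varphi}\cdot\nabla\psi^{t',\varphi'}.
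\]
This is the mild solution of \eqref{OU} whose initial value is a white noise of intensity $\chi(\rho_0)$ independent of $\mathcal N$.
\end{definition}

\section{A variance inequality out of equilibrium}\label{sec_var}

Given the trajectory $(\eta_s)$, let $X$ be the random walk on $\T^d_N$ with time-dependent generator $a(\eta_s(x))\Delta_N$. This is the \emph{second class particle}. The pair $(\eta_s,X_s)$ is a Markov process, and we write $\E_{\eta,x}$ for its expectation. Since $g(k)+a(k)=g(k+1)$, the process $\eta_s+\delta_{X_s}$ again has generator $L_N$. Hence
\begin{equation}\label{commute}
D_xP_tF(\eta)=\E_{\eta,x}\big[D_{X_t}F(\eta_t)\big].
\end{equation}
The laws $\nu_\rho$ increase stochastically in $\rho$. Adding particles one at a time, we obtain a coupling
\begin{equation}\label{dominate}
\eta_t\leq\bar\eta_t\;\;\textrm{for all}\;\;t\geq0,
\end{equation}
where $\bar\eta$ is the stationary process with marginal $\bar\nu$.

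The first lemma shows that one half of \eqref{mecke} survives out of equilibrium.

\begin{lem}\label{lem_insert}
For every $t\geq0$, the density $\mu_t/\bar\nu$ is nonincreasing in $\eta$. Consequently, for every $F\geq0$ and $x\in\T^d_N$,
\begin{equation}\label{insert}
\mu_t\big[g(\eta(x))F(\eta-\delta_x)\big]\leq\bar\phi\,\mu_t[F].
\end{equation}
\end{lem}

\begin{proof}
The density $f_0=\mu_0/\bar\nu$ is a constant multiple of $\prod_x(\Phi(\rho_0^N(x))/\bar\phi)^{\eta(x)}$, so $D_xf_0\leq0$. By reversibility, $f_t=\mu_t/\bar\nu$ equals $P_tf_0$. Thus $D_xf_t\leq0$ by \eqref{commute}. By \eqref{mecke}, the left side of \eqref{insert} equals $\bar\phi\,\bar\nu[F(\eta)f_t(\eta+\delta_x)]\leq\bar\phi\,\bar\nu[Ff_t]$.
\end{proof}

The coefficient $a$ may vanish. We measure this by the microscopic time that a site needs to accumulate one unit of $a$. For $s\in[0,T]$, let
\[
\ell_0(s,x)=N^2(T-s)\wedge\inf\Big\{\tau\geq0:\int_0^\tau a\big(\eta_{s+\sigma/N^2}(x)\big)\dd\sigma\geq1\Big\},\qquad\ell=\ell_0\vee1.
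\]
If $\inf a>0$, then $\ell$ is bounded. In general we have the following estimate, which is proved in Appendix~\ref{sec_wait}.

\begin{prop}\label{prop_wait}
For all $N$, $s\leq T$, $x$, and $\tau\geq1$, we have $\PP(\ell(s,x)>\tau)\leq C\exp(-c\tau^{1/3})$. In particular, $\E[\ell(s,x)^4]\leq C$.
\end{prop}

The next lemma is deterministic and holds for every trajectory.

\begin{lem}\label{lem_dual}
Let $h:[0,T]\times\T^d_N\to\mathbb R$ be bounded and measurable, and let $\psi$ solve
\begin{equation}\label{quenched}
\partial_s\psi+a(\eta_s(x))\Delta_N\psi=-h,\qquad\psi(T)=0.
\end{equation}
Then
\[
\norm{\psi(0)}_N+\sup_{s\leq T}\norm{\nabla_N\psi(s)}_N+\norm{\ell^{-1}\Delta_N\psi}_{N,T}\leq C\norm{\ell h}_{N,T}.
\]
\end{lem}

\begin{proof}
Write $a=a(\eta_s(x))$, $v=\Delta_N\psi$, and $w=av+h=-\partial_s\psi$. Testing \eqref{quenched} with $v$ gives, for every $s\leq T$,
\begin{equation}\label{energy}
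\frac12\norm{\nabla_N\psi(s)}_N^2+\int_s^T\norm{a^{\frac12}v}_N^2=-\int_s^T\langle h,v\rangle_N\leq\norm{\ell h}_{N,T}\norm{\ell^{-1}v}_{N,T}.
\end{equation}

We next control $v$ where $a$ vanishes. Fix $(s,x)$ with $s<T$, and let $I=[s,s+N^{-2}\ell_0(s,x)]$. Since $\partial_sv=-\Delta_Nw$,
\[
|v(s,x)|\leq|v(r,x)|+\int_I|\Delta_Nw(r',x)|\dd r'\quad\textrm{for every}\;\;r\in I.
\]
If $T\in I$, we take $r=T$, where $v=0$. Otherwise $N^2a(\eta_r(x))\dd r$ is a probability measure on $I$, and we average in $r$ against it. In both cases,
\[
|v(s,x)|\leq N^2\int_IB(r,x)\dd r\leq\ell(s,x)\,\mathcal MB(s,x),\qquad B:=|av|+N^{-2}|\Delta_Nw|,
\]
where $\mathcal M$ is the uncentered Hardy--Littlewood maximal operator in time. The operator $N^{-2}\Delta_N$ has norm at most $4d$. The maximal inequality therefore gives
\begin{equation}\label{maximal}
\norm{\ell^{-1}v}_{N,T}\leq C\big(\norm{a^{\frac12}v}_{N,T}+\norm{h}_{N,T}\big).
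\end{equation}
Inserting \eqref{maximal} into \eqref{energy} with $s=0$, and using $\ell\geq1$, we find $\norm{a^{1/2}v}_{N,T}\leq C\norm{\ell h}_{N,T}$. The bounds on $\ell^{-1}v$ and $\nabla_N\psi$ now follow from \eqref{maximal} and \eqref{energy}. Finally, $\norm{\psi(0)}_N\leq\sqrt T\norm{w}_{N,T}\leq C\norm{\ell h}_{N,T}$.
\end{proof}

\begin{thm}\label{thm_var}
Let $F_s(\eta)$ be measurable, and assume that $F_s(0)$ and $D_xF_s(\eta)$ are bounded. Set $Z=\int_0^TF_s(\eta_s)\dd s$ and $h(s,x)=D_xF_s(\eta_s)$. Then
\begin{equation}\label{var1}
N^{-d}\Var(Z)\leq C\,\E\big[\norm{\ell h}_{N,T}^2\big].
\end{equation}
If $|D_xF_s|\leq m\one_J(s)$ for a constant $m$ and an interval $J\subset[0,T]$, then
\begin{equation}\label{var2}
N^{-d}\Var(Z)\leq Cm^2|J|^{\frac32}.
\end{equation}
\end{thm}

\begin{proof}
Let $U_s=\int_s^TP_{r-s}F_r\dd r$. The process $U_t(\eta_t)+\int_0^tF_s(\eta_s)\dd s$ is a martingale with terminal value $Z$. A jump from $x$ to $y$ changes $U_s$ by $(D_yU_s-D_xU_s)(\eta-\delta_x)$. Hence
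\[
\Var(Z)=\Var_{\mu_0}(U_0)+N^2\int_0^T\sum_x\sum_{y\sim x}\mu_s\Big[g(\eta(x))\,(D_yU_s-D_xU_s)^2(\eta-\delta_x)\Big]\dd s.
\]
In the last sum, each site $x$ has its own background configuration $\eta-\delta_x$. Lemma~\ref{lem_insert} replaces all of them by $\eta$. Together with Lemma~\ref{lem_poincare}, this gives
\[
N^{-d}\Var(Z)\leq C\,\E\norm{D_\cdot U_0(\eta_0)}_N^2+2\bar\phi\int_0^T\E\norm{\nabla_ND_\cdot U_s(\eta_s)}_N^2\dd s.
\]
Given the trajectory, the solution $\psi(s,x)$ of \eqref{quenched} is the mean of $\int_s^Th(r,X_r)\dd r$ for the walk started from $X_s=x$. By \eqref{commute} and the Markov property, $D_xU_s(\eta_s)=\E[\psi(s,x)\mid\eta_s]$. Jensen's inequality now yields
\begin{equation}\label{var0}
N^{-d}\Var(Z)\leq C\,\E\Big[\norm{\psi(0)}_N^2+\int_0^T\norm{\nabla_N\psi(s)}_N^2\dd s\Big],
\end{equation}
and \eqref{var1} follows from Lemma~\ref{lem_dual}.

Under the second hypothesis, the random walk representation gives $|\psi|\leq m|J|$. By Lemma~\ref{lem_dual},
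\[
\int_0^T\norm{\nabla_N\psi}_N^2\dd s\leq\norm{\ell\psi}_{N,T}\norm{\ell^{-1}\Delta_N\psi}_{N,T}\leq Cm^2|J|\,\norm{\ell}_{N,T}\norm{\ell\one_J}_{N,T}.
\]
The expectation of the right side is at most $Cm^2|J|^{3/2}$ by Proposition~\ref{prop_wait}. With \eqref{var0}, this proves \eqref{var2}.
\end{proof}

\section{The Boltzmann--Gibbs principle}\label{sec_bg}

For the functional in Theorem~\ref{thm_bg} we have $h=Ha(\eta_s(x))+K$, which is not small. We will first let the dynamics act on the functional for a long microscopic time $\tau$. This replaces $a(\eta(x))$ by the mean rate of the second class particle,
\[
\alpha^N_\tau(\eta,x)=\E_{\eta,x}\big[a\big(\eta_{\tau/N^2}(X_{\tau/N^2})\big)\big]\in[0,A].
\]
The following two lemmas show that $\alpha^N_\tau$ is almost local, and that in equilibrium it converges weakly to $\Phi'(\rho)$.

\begin{lem}\label{lem_local}
For every $\tau\in\N$ there is a local function $\alpha_\tau$ with values in $[0,A]$, equal to $g(1)$ on the empty configuration, such that
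\[
\limsup_{N\to\infty}\;\sup_{\mu,x}\;\mu\big[|\alpha^N_\tau(\eta,x)-\alpha_\tau(S_x\eta)|\big]\leq\tau^{-1}.
\]
The supremum is over $x\in\T^d_N$ and all laws $\mu$ with $\mu[\eta(y)]\leq\bar\rho$ for every $y$.
\end{lem}

\begin{proof}
Take $x=0$, and use microscopic units of time and space. Let $Q_R=\{|z|_\infty\leq R\}$ and $\eta'=\eta\one_{Q_{2R}}$. Construct the process started from $\eta$ by adding the remaining particles, one at a time, to the process started from $\eta'$. The number of jumps of any added particle up to time $\tau$ is dominated by a Poisson variable $\Pi$ of mean $2dA\tau$.

Run the second class particle from the origin in both environments with the same clocks. The two copies agree and see the same occupation number, unless they leave $Q_R$ or an added particle enters $Q_R$. Therefore
\[
\mu\big[|\alpha^N_\tau(\eta,0)-\alpha^N_\tau(\eta',0)|\big]\leq A\,\PP(\Pi>R)+A\bar\rho\sum_{z\in\Z^d\setminus Q_{2R}}\PP(\Pi\geq|z|_\infty-R).
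\]
Fix $R$ so large that the right side is at most $\tau^{-1}$. Define $\alpha_\tau(\eta)$ in the same way as $\alpha^N_\tau(\eta',0)$, but for the process on $\Z^d$ started from the finite configuration $\eta'$. The processes on $\Z^d$ and on the torus agree until a particle reaches distance $N/2-1$ from the origin. Hence
\[
|\alpha^N_\tau(\eta',0)-\alpha_\tau(\eta)|\leq A\Big(1+\sum_{z\in Q_{2R}}\eta(z)\Big)\PP(\Pi\geq N/2-2R-1),
\]
and the mean of the right side tends to zero uniformly in $\mu$.
\end{proof}

\begin{lem}\label{lem_weak}
For every $\rho\in[0,\bar\rho]$, $\alpha_\tau\rightharpoonup\Phi'(\rho)$ weakly in $L^2(\nu_\rho)$ as $\tau\to\infty$.
\end{lem}

\begin{proof}
If $\rho=0$, then $\alpha_\tau=g(1)=\Phi'(0)$ almost surely. Let $\rho>0$, $\phi=\Phi(\rho)$, and $\nu=\nu_\rho$. Since the $\alpha_\tau$ are uniformly bounded, it suffices by Lemma~\ref{lem_local} to prove, for every bounded local $G$, that
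\begin{equation}\label{weak_goal}
\lim_{\tau\to\infty}\limsup_{N\to\infty}\big|\nu\big[G\cdot(\alpha^N_\tau(\cdot,0)-\Phi'(\rho))\big]\big|=0.
\end{equation}
Constants in this proof may depend on $G$ and $\rho$, and $\norm{\cdot}$ is the norm of $L^2(\nu)$.

Let $\Gamma=\sum_xV_\rho(\eta(x))$, with $V_\rho$ from \eqref{Vrho}. By \eqref{commute}, $\alpha^N_\tau(\cdot,0)-\Phi'(\rho)=D_0P_{\tau/N^2}\Gamma$. Define
\[
W(\eta)=g(\eta(0))G(\eta-\delta_0)-\phi G(\eta),\qquad\Gamma_W(\eta)=\sum_xW(S_x\eta),\qquad F=P_{\tau/N^2}\Gamma_W.
\]
By \eqref{mecke}, translation invariance, and reversibility,
\begin{equation}\label{weak1}
\phi\,\nu\big[G\,D_0P_{\tau/N^2}\Gamma\big]=\nu\big[W\,P_{\tau/N^2}\Gamma\big]=N^{-d}\,\nu[\Gamma F].
\end{equation}
The function $W$ is local and centered, so $\norm{\Gamma_W}^2\leq CN^d$. The spectral theorem gives
\begin{equation}\label{weak2}
\norm{F}^2\leq CN^d\quad\textrm{and}\quad\mathcal D(F)\leq C\tau^{-1}N^d.
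\end{equation}

Let $k<N/2$. Apply \eqref{stein2} with $y=x_j:=x+je_1/N$, average over $j\in\{1,\ldots,k\}$, and sum over $x$. This gives
\[
|\nu[\Gamma F]|\leq\frac Ck\sum_{j=1}^k\sum_x\norm{D_xF-D_{x_j}F}+\norm{F}\,\Big\|\frac1k\sum_{j=1}^k\sum_x\theta_\rho(\eta(x))\big(g(\eta(x_j))-\phi\big)\Big\|.
\]
By telescoping along the segment from $x$ to $x_j$, the first term is at most $CkN^{d/2}\mathcal D(F)^{1/2}$. In the second term, both factors of each summand are centered by \eqref{thetarho}, and the pairs $\{x,x_j\}$ are distinct. The summands are therefore orthogonal, and the last norm is at most $CN^{d/2}k^{-1/2}$. By \eqref{weak2}, the quantity \eqref{weak1} is bounded by $C(k\tau^{-1/2}+k^{-1/2})$. Letting $N$, then $\tau$, and then $k$ tend to infinity proves \eqref{weak_goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_bg}]
Fix $\delta\in(0,1)$, and let $Z$ be the random variable in the statement. The proof has three steps.

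\textbf{Step 1: From weak to strong convergence.} By Lemma~\ref{lem_weak} and dominated convergence, $\alpha_\tau(\eta)-\Phi'(\rho(s,x))$ converges weakly to zero in $L^2(\dd s\dd x\,\nu_{\rho(s,x)}(\mathrm d\eta))$. Mazur's lemma provides a finite convex combination $\alpha=\sum_ic_i\alpha_{\tau_i}$, with all $\tau_i\geq\delta^{-1}$, such that
\[
\int_0^T\!\!\int_{\T^d}\nu_{\rho(s,x)}\big[(\alpha-\Phi'(\rho(s,x)))^2\big]\dd x\dd s\leq\delta^2.
\]
Choose a continuous function $b$ with $0\leq b\leq\max_{[0,\bar\rho]}\Phi'$ and $\norm{b-\Phi'(\rho)}_{L^2([0,T]\times\T^d)}\leq\delta$. Expanding the square and applying Proposition~\ref{prop_hydro} to the local functions $1,\alpha,\alpha^2$, we obtain
\begin{equation}\label{bg1}
\limsup_{N\to\infty}\int_0^TN^{-d}\sum_x\E\big[(\alpha(S_x\eta_s)-b(s,x))^2\big]\dd s\leq4\delta^2.
\end{equation}

\textbf{Step 2: Insertion of the semigroup.} Extend $H$ by zero outside $[0,T]$, and let $G_s(\eta)=\sum_xH(s,x)g(\eta(x))$. Fix $\tau$ and set $\sigma=\tau/N^2$. We claim that
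\begin{equation}\label{bg2}
\lim_{N\to\infty}N^{-d}\Var\Big(\int_0^T\big(G_s-P_\sigma G_s\big)(\eta_s)\dd s\Big)=0.
\end{equation}
For $\sigma\leq1$, the integral equals
\[
\int_0^{T+1}(G_s-G_{s-\sigma})(\eta_s)\dd s+\int_0^T\xi_s\dd s,\qquad\xi_s:=G_s(\eta_{s+\sigma})-P_\sigma G_s(\eta_s).
\]
We have $|D_x(G_s-G_{s-\sigma})|\leq A|H(s,x)-H(s-\sigma,x)|$, and this deterministic bound tends to zero in $\norm{\cdot}_{N,T+1}$. By \eqref{var1} on $[0,T+1]$ and Proposition~\ref{prop_wait}, the first term has variance $o(N^d)$.

The variable $\xi_s$ is the increment over $[s,s+\sigma]$ of the martingale $r\mapsto P_{s+\sigma-r}G_s(\eta_r)$. By \eqref{commute}, the jumps of this martingale are at most $2A\norm{H}_\infty$. By \eqref{dominate}, their expected number is at most $2d\bar\phi\,\tau N^d$. Thus $\E[\xi_s^2]\leq C\norm{H}_\infty^2\tau N^d$, while $\E[\xi_s\xi_{s'}]=0$ for $|s-s'|\geq\sigma$. The second term therefore has variance $O(\tau^2N^{d-2})$, which proves \eqref{bg2}.

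\textbf{Step 3: The conclusion.} By \eqref{bg2}, we may replace $Z$ by $\int_0^TF_s(\eta_s)\dd s$, where
\[
F_s(\eta)=\sum_ic_iP_{\tau_i/N^2}G_s(\eta)+\sum_xK(s,x)\eta(x).
\]
In time $\tau_i/N^2$ the second class particle makes at most a Poisson number of steps of length $1/N$. It follows from \eqref{commute} and the uniform continuity of $H$ that, uniformly in $(s,x,\eta)$,
\[
D_xF_s(\eta)=H(s,x)\sum_ic_i\,\alpha^N_{\tau_i}(\eta,x)+K(s,x)+o(1).
\]
Write $h(s,x)=D_xF_s(\eta_s)=(Hb+K)(s,x)+\zeta(s,x)$. Then $|\zeta|\leq C\norm{H}_\infty$, and Lemma~\ref{lem_local} and \eqref{bg1} give
\[
\limsup_{N\to\infty}\int_0^TN^{-d}\sum_x\E|\zeta(s,x)|\dd s\leq C\norm{H}_\infty\delta.
\]
The function $Hb+K$ is deterministic, and $\E[\ell^2\zeta^2]\leq\E[\ell^4]^{1/2}\,\E[\zeta^4]^{1/2}$. By \eqref{var1} and Proposition~\ref{prop_wait},
\[
\limsup_{N\to\infty}N^{-d}\Var(Z)\leq C\int_0^T\!\!\int_{\T^d}|Hb+K|^2+C\norm{H}_\infty^2\,\delta^{\frac12}.
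\]
The constants do not depend on $\delta$. Letting $\delta\to0$ completes the proof.
\end{proof}

\section{Stable estimates and convergence}\label{sec_clt}

For a smooth function $\psi$ on $[0,t]\times\T^d$, Dynkin's formula gives
\begin{equation}\label{dynkin}
Y^N_t(\psi(t))=Y^N_0(\psi(0))+M^N_t(\psi)+I^N_t(\psi).
\end{equation}
Here $I^N_t(\psi)$ is the centered version of
\[
N^{-\frac d2}\int_0^t\sum_x\big(\partial_s\psi(s,x)\,\eta_s(x)+\Delta_N\psi(s,x)\,g(\eta_s(x))\big)\dd s,
\]
and $M^N(\psi)$ is a martingale with jumps of size $O(N^{-d/2-1})$. By Proposition~\ref{prop_hydro}, its predictable brackets satisfy, in $L^1(\PP)$,
\begin{equation}\label{bracket}
\begin{aligned}
\langle M^N(\psi),M^N(\psi')\rangle_t&=\int_0^tN^{2-d}\sum_x\sum_{y\sim x}g(\eta_s(x))\big(\psi(y)-\psi(x)\big)\big(\psi'(y)-\psi'(x)\big)\dd s\\
&\longrightarrow2\int_0^t\!\!\int_{\T^d}\Phi(\rho)\nabla\psi\cdot\nabla\psi'.
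\end{aligned}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm_clt}]
We prove tightness and then identify the limit.

\textbf{Step 1: Tightness.} Let $\varphi\in C^\infty(\T^d)$ be independent of time. By \eqref{var2},
\[
\E\big[|I^N_t(\varphi)-I^N_s(\varphi)|^2\big]\leq C\norm{\varphi}_{C^2}^2|t-s|^{\frac32}.
\]
Kolmogorov's criterion shows that $I^N(\varphi)$ is tight in $C([0,T])$ and bounds the second moment of its supremum. By \eqref{bracket} and the martingale central limit theorem \cite[Chapter~VIII]{JS}, $M^N(\varphi)$ converges to a continuous process. Doob's inequality, \eqref{dominate}, and the independence of the initial occupation numbers now give
\begin{equation}\label{sup_bound}
\E\Big[\sup_{t\leq T}|Y^N_t(\varphi)|^2\Big]\leq C\norm{\varphi}_{C^2}^2.
\end{equation}
Summing \eqref{sup_bound} over the trigonometric basis bounds $\E[\sup_t\norm{Y^N_t}_{H^{-\beta'}}^2]$ for every $\beta'>\frac d2+2$. The embedding $H^{-\beta'}\subset H^{-\beta}$ is compact for $\beta'<\beta$, and each coordinate $Y^N(\varphi)$ is tight with continuous limit points. Hence $Y^N$ is tight in $D([0,T];H^{-\beta})$, and its limit points are continuous.

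\textbf{Step 2: Identification of the limit.} Fix $t_1,\ldots,t_n\in[0,T]$ and smooth $\varphi_1,\ldots,\varphi_n$. For $\delta>0$, choose smooth functions $\psi_j$ with $\psi_j(t_j)=\varphi_j$ that converge to $\psi^{t_j,\varphi_j}$ in $\mathcal W_{t_j}$ as $\delta\to0$. Since $\Delta_N\psi_j\to\Delta\psi_j$ uniformly, \eqref{var2} and Theorem~\ref{thm_bg} give
\[
\limsup_{N\to\infty}\E\big[I^N_{t_j}(\psi_j)^2\big]\leq C\int_0^{t_j}\!\!\int_{\T^d}\big|\partial_s\psi_j+\Phi'(\rho)\Delta\psi_j\big|^2.
\]
By \eqref{backward}, the right side tends to zero as $\delta\to0$.

Consider the remaining terms $Y^N_0(\psi_j(0))+M^N_{t_j}(\psi_j)$ of \eqref{dynkin}. They are the terminal values of martingales that first reveal the independent initial occupation numbers one at a time, and then follow the dynamics. These martingales satisfy the Lindeberg condition. By \eqref{as_init} and \eqref{bracket}, their brackets converge in probability to
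\[
\int_{\T^d}\chi(\rho_0)\psi_i(0)\psi_j(0)+2\int_0^{t_i\wedge t_j}\!\!\int_{\T^d}\Phi(\rho)\nabla\psi_i\cdot\nabla\psi_j.
\]
The terms therefore converge jointly to a centered Gaussian vector with this covariance. As $\delta\to0$, the covariance converges to that of Definition~\ref{def_OU}. Hence $(Y^N_{t_j}(\varphi_j))_{j}$ converges in law to $(Y_{t_j}(\varphi_j))_j$, which completes the proof.
\end{proof}

\section{The hydrodynamic centering}\label{sec_bias}

In this section $\rho_0$ is smooth and positive. Then $\rho$ is smooth and bounded away from zero on $[0,T]\times\T^d$, and constants may depend on $\rho$. We write
\[
\phi_x=\Phi(\rho(t,x)),\qquad V_x=V_{\rho(t,x)}(\eta(x)),\qquad\nu^t=\bigotimes_x\nu_{\rho(t,x)},\qquad f=\mu_t/\nu^t.
\]
The relative entropy and its dissipation are
\[
\mathcal H(t)=\mu_t[\log f],\qquad\mathcal E(t)=N^2\sum_{\{x,y\}}\nu^t\Big[\big(\sqrt{f(\eta+\delta_y)}-\sqrt{f(\eta+\delta_x)}\big)^2\Big].
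\]
We use the entropy inequality $\gamma\,\mu_t[F]\leq\mathcal H(t)+\log\nu^t[e^{\gamma F}]$ for $\gamma>0$. Fix $\varepsilon\in(0,\frac12)$ and set $r_N=N^{(d-2)^++(d+2)\varepsilon}$. The following is the analogue of the main estimate of \cite{JM}.

\begin{lem}\label{lem_JM}
For every $\delta>0$ there exists $C>0$ such that, for all $t\leq T$ and $G:\T^d_N\to[-1,1]$,
\[
\sum_xG(x)\,\mu_t[V_x]\leq\delta\,\mathcal E(t)+C\big(\mathcal H(t)+r_N\big).
\]
\end{lem}

\begin{proof}
Let $w_x=G(x)\phi_x\theta_{\rho(t,x)}(\eta(x))$. By \eqref{thetarho}, these variables are independent and centered under $\nu^t$, and $|w_x|\leq C(1+\eta(x))$. By \eqref{stein1}, the left side equals $\sum_x\nu^t[w_xD_xf]$.

Partition the torus into boxes $B$ whose sides contain between $n$ and $2n$ sites, where $n=\lfloor N^{1-\varepsilon}\rfloor$. There are at most $CN^{d\varepsilon}$ boxes. We denote the average over $B$ by a subscript, and split $w_x=(w_x-w_B)+w_B$.

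\textbf{Step 1: The oscillating part.} Let $\Delta_B$ be the graph Laplacian of $B$, and let
\[
\mathcal Q(w)=\sum_B\sum_{x\in B}(w_x-w_B)\big((-\Delta_B)^{-1}(w-w_B)\big)(x).
\]
Lemma~\ref{lem_insert} gives $f(\eta+\delta_x)\leq(\bar\phi/\phi_x)f(\eta)\leq Cf(\eta)$. Hence
\[
(D_yf-D_xf)^2\leq Cf(\eta)\big(\sqrt{f(\eta+\delta_y)}-\sqrt{f(\eta+\delta_x)}\big)^2.
\]
Summation by parts in each box and Young's inequality then yield
\begin{equation}\label{JM1}
\sum_B\sum_{x\in B}\nu^t\big[(w_x-w_B)D_xf\big]\leq\delta\,\mathcal E(t)+C\delta^{-1}N^{-2}\mu_t[\mathcal Q(w)].
\end{equation}
The eigenvalues of $-\Delta_B$ are indexed by $k\in\N_0^d$ with $|k|_\infty<2n$, and they are at least $c|k|^2/n^2$. The nonnegative quadratic form $\mathcal Q$ therefore satisfies
\[
\norm{\mathcal Q}_{\mathrm{op}}\leq Cn^2\quad\textrm{and}\quad N^{-2}\tr\mathcal Q\leq CN^{(d-2)^+}\log N.
\]

Let $w'_x$ be the variable $w_x\one_{\{\eta(x)\leq N^\varepsilon\}}$, centered under $\nu^t$. Then $|w'_x|\leq m:=CN^\varepsilon$. By \eqref{dominate} and \eqref{tail}, $\mu_t[\mathcal Q(w-w')]\leq CN^{d+2}e^{-cN^\varepsilon}$. Let $\xi$ be a standard Gaussian vector. Hoeffding's lemma gives
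\[
\nu^t\big[e^{\gamma\mathcal Q(w')}\big]=\E_\xi\,\nu^t\big[e^{\sqrt{2\gamma}\,\xi\cdot\mathcal Q^{1/2}w'}\big]\leq\E_\xi\big[e^{\gamma m^2\mathcal Q(\xi)}\big]\leq e^{2\gamma m^2\tr\mathcal Q},
\]
provided that $4\gamma m^2\norm{\mathcal Q}_{\mathrm{op}}\leq1$. Since $mn\leq CN$, we may take $\gamma=cN^{-2}$. The entropy inequality now gives $N^{-2}\mu_t[\mathcal Q(w)]\leq C(\mathcal H(t)+r_N)$, which we insert into \eqref{JM1}.

\textbf{Step 2: The averages.} Let $z_x=g(\eta(x))/\phi_x-1$. These variables are also independent and centered under $\nu^t$, with $|z_x|\leq C(1+\eta(x))$. Removing a particle from $x$ changes $w_B$ by at most $C(1+\eta(x))/|B|$. By \eqref{mecke} and \eqref{dominate},
\[
\sum_{x\in B}\nu^t[w_BD_xf]=\sum_{x\in B}\mu_t\Big[\frac{g(\eta(x))}{\phi_x}w_B(\eta-\delta_x)-w_B(\eta)\Big]\leq|B|\,\mu_t[w_B^2+z_B^2]+C.
\]
Let $\mathcal G_B=\{\eta_B\leq\bar\rho+1\}$. By \eqref{dominate}, the complement of $\mathcal G_B$ contributes at most $C|B|e^{-c|B|}$ to the right side. On $\mathcal G_B$, both $w_B$ and $z_B$ are bounded. Bernstein's inequality therefore gives, for a fixed small $\gamma>0$,
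\[
\nu^t\big[\exp\big(\gamma|B|(w_B^2+z_B^2)\one_{\mathcal G_B}\big)\big]\leq C.
\]
The boxes are independent under $\nu^t$, so the entropy inequality yields
\[
\sum_B\sum_{x\in B}\nu^t[w_BD_xf]\leq C\big(\mathcal H(t)+N^{d\varepsilon}\big).
\]
Together with Step 1, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_bias}]
We have $\mathcal H(0)=0$ and $\mathcal H'(t)=\mu_t[L_N\log f]-\mu_t[\partial_t\log\nu^t]$. The inequality $u\log(v/u)\leq v-u-(\sqrt v-\sqrt u)^2$ and \eqref{mecke} give
\[
\mu_t[L_N\log f]+c\,\mathcal E(t)\leq\nu^t[L_Nf]=\sum_x\frac{\Delta_N\phi_x}{\phi_x}\,\mu_t\big[g(\eta(x))-\phi_x\big],
\]
where we used $\sum_x\Delta_N\phi_x=0$. By \eqref{hydro},
\[
\partial_t\log\nu^t=\sum_x\frac{\Delta\phi_x}{\phi_x}\,\Phi'(\rho(t,x))\big(\eta(x)-\rho(t,x)\big).
\]
Since $\Delta_N\phi-\Delta\phi=O(N^{-2})$, it follows that
\[
\mathcal H'(t)+c\,\mathcal E(t)\leq\sum_x\frac{\Delta\phi_x}{\phi_x}\,\mu_t[V_x]+CN^{d-2}.
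\]
Lemma~\ref{lem_JM} with a small $\delta$ and Gr\"onwall's inequality yield $\sup_{t\leq T}\mathcal H(t)+\int_0^T\mathcal E\leq Cr_N$. A second application of Lemma~\ref{lem_JM}, to $\pm G$, gives, for every bounded $G$,
\begin{equation}\label{Vint}
\int_0^T\Big|\sum_xG(s,x)\,\mu_s[V_x]\Big|\dd s\leq C\norm{G}_\infty r_N.
\end{equation}

Let $\psi=\psi^{t,\varphi}$. Schauder estimates give $\sup_s\norm{\psi(s)}_{C^4}\leq C\norm{\varphi}_{C^5}$. By \eqref{hydro}, \eqref{backward}, and summation by parts,
\[
\frac{\mathrm d}{\mathrm ds}\big\langle\psi(s),\E[\eta_s]-\rho(s)\big\rangle_N=N^{-d}\sum_x\Delta\psi(s,x)\,\mu_s[V_x]+O\big(N^{-2}\norm{\varphi}_{C^5}\big).
\]
The pairing on the left vanishes at $s=0$, and $\langle\varphi,\rho(t)\rangle_N=\int\rho(t)\varphi+O(N^{-2}\norm{\varphi}_{C^2})$. Integrating in time and using \eqref{Vint} proves \eqref{bias}, after renaming $\varepsilon$.

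If $d\leq3$, then $\frac d2<d\wedge2$. Hence $N^{d/2}(\E[\pi^N_t]-\rho(t))\to0$ in $H^{-\beta}$ for $\beta>\frac d2+5$, uniformly in $t\leq T$, and Theorem~\ref{thm_clt} applies.

Finally, let $g(k)=k$ and $\rho_0(x)=2+\cos(2\pi x_1)$. Then
\[
\E[\eta_t(x)]=2+e^{-\lambda_Nt}\cos(2\pi x_1),\qquad\lambda_N=4N^2\sin^2(\pi/N)=4\pi^2-\tfrac43\pi^4N^{-2}+O(N^{-4}).
\]
For $\varphi=\cos(2\pi x_1)$ and $t>0$, the difference in \eqref{bias} is of exact order $N^{-2}$. This is not $o(N^{-d/2})$ if $d\geq4$.
\end{proof}

\appendix

\section{The waiting time estimate}\label{sec_wait}

\begin{proof}[Proof of Proposition~\ref{prop_wait}]
Since $\ell\leq1\vee TN^2$, we may assume that $N$ is large and that $1\leq\tau\leq TN^2$. We run the stationary process $\bar\eta$ of \eqref{dominate} in microscopic time, with generator $N^{-2}L_N$. We have $a(\eta(x))\geq g(1)\one_{\{\bar\eta(x)=0\}}$. By stationarity, it suffices to bound the probability of the event
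\[
\mathcal A=\Big\{\int_0^\tau\one_{\{\bar\eta_\sigma(x)=0\}}\dd\sigma\leq\frac1{g(1)}\Big\}.
\]
Let $p=\bar\nu(\eta(x)=0)$, and apply Lemma~\ref{lem_stein} with $\rho=\bar\rho$ and $V=1-p^{-1}\one_{\{0\}}$. The resulting function $\theta$ is nonnegative and bounded. Let $k=\lceil\tau^{1/3}\rceil<N$ and $x_j=x+je_1/N$, and define
\[
\mathcal B=\Big\{\max_{0\leq j\leq k}\eta(x_j)>k\Big\}\cup\Big\{\frac{\norm{\theta}_\infty}k\sum_{j=1}^k\big(g(\eta(x_j))-\bar\phi\big)>\frac12\Big\}.
\]
By \eqref{tail} and Cram\'er's bound, $\bar\nu(\mathcal B)\leq Ce^{-ck}$.

\textbf{Step 1: The process rarely visits $\mathcal B$.} By reversibility, the expected number of entrances to $\mathcal B$ up to time $\tau$ equals the expected number of exits. This is at most $\tau\,\bar\nu[\one_{\mathcal B}\,r]$, where $r$ is the total rate of the jumps that involve one of the sites $x_0,\ldots,x_k$. Since $\bar\nu[r^2]\leq Ck^2$, the probability of visiting $\mathcal B$ up to time $\tau$ is at most $C\tau ke^{-ck}$.

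\textbf{Step 2: A spectral bound outside $\mathcal B$.} Let $F\in L^2(\bar\nu)$ vanish on $\mathcal B$. Apply \eqref{stein2} to $F^2$ with $y=x_j$, and average over $j\in\{1,\ldots,k\}$. By the definition of $\mathcal B$, the last term of \eqref{stein2} contributes at most $\frac12\bar\nu[F^2]$. Hence
\[
\frac12\bar\nu[F^2]\leq\frac1p\,\bar\nu\big[F^2\one_{\{\eta(x)=0\}}\big]+C\max_{1\leq j\leq k}\bar\nu\Big[\big|F^2(\eta+\delta_x)-F^2(\eta+\delta_{x_j})\big|\Big].
\]
By \eqref{mecke}, for $0\leq j\leq k$,
\[
\bar\phi\,\bar\nu[F^2(\eta+\delta_{x_j})]=\bar\nu[g(\eta(x_j))F^2]\leq Ak\,\bar\nu[F^2].
\]
By telescoping, $\bar\phi\,\bar\nu[(D_xF-D_{x_j}F)^2]\leq k\,\mathcal D(F)$. The maximum above is therefore at most $Ck\,\mathcal D(F)^{1/2}\bar\nu[F^2]^{1/2}$, and we obtain
\[
\bar\nu[F^2]\leq Ck^2\Big(\mathcal D(F)+\bar\nu\big[F^2\one_{\{\eta(x)=0\}}\big]\Big).
\]
The Feynman--Kac formula for the process killed on $\mathcal B$ now gives
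\[
\E\Big[\exp\Big(-\int_0^\tau\one_{\{\bar\eta_\sigma(x)=0\}}\dd\sigma\Big);\ \bar\eta_\sigma\notin\mathcal B\;\textrm{for all}\;\sigma\leq\tau\Big]\leq e^{-c\tau/k^2}.
\]
Combining the two steps, $\PP(\mathcal A)\leq e^{1/g(1)}e^{-c\tau/k^2}+C\tau ke^{-ck}\leq C\exp(-c\tau^{1/3})$.
\end{proof}

\end{document}
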